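# A steady Navier–Stokes flow with a point singularity and no force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a nonzero finite-energy distributional solution of the unforced stationary Navier–Stokes equations on $\mathbb R^3$ that is smooth except at one point. Near that point it is bounded by $C|x|^{-1}\log^K(2/|x|)$. It lies in $L^q$ for all $3/2<q<3$ and in $H^s$ for all $s<1/2$. Thus the classical regularity theorems are sharp even when the singular point exerts no force on the fluid.

## 1. Introduction

Consider
$$-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=F,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^3.\tag{1.1}$$
Cannone and Karch [3] used the spaces $\mathcal{PM}^a=\{v:|\xi|^a\hat v\in L^\infty\}$ to study Navier–Stokes solutions that never become smooth. Their examples, the Landau jets, have a $1/|x|$ singularity sustained by a force $b\delta_0$. As they point out in their last section, for $F=0$ this gives a loss of smoothness only pointwise, and not in the sense of distributions. Šverák [16] recorded the regularity of unforced distributional solutions as an open problem.

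The best previous results are as follows.

* **Regularity.** Kim and Kozono [10], improving on Choe and Kim [5], proved that a smooth unforced solution in a punctured ball extends smoothly to the centre if $u\in L^3$ or $u=o(1/|x|)$. Unforced distributional solutions are also regular if they are small in $L^{3,\infty}$ [10, 14], or if they are $(-1)$-homogeneous and smooth away from the origin [16]. In dimensions $n\ge4$, any bound $|u|\le C/|x|$ suffices [2].
* **Irregular solutions.** Convex integration gives irregular steady solutions in dimensions $n\geq4$ (Luo [13]) and in infinite-energy classes (Cheskidov and Hou [4]). Zhao [18] recently reached $L^2(\mathbb R^3)$.

To my knowledge, no unforced $L^2_{\rm loc}$ solution in three dimensions was known with an isolated singularity, and the range $2<q<3$ was open. We settle this whole range and come within a logarithm of the critical rate.

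**Theorem 1.** *There is a nonzero, axisymmetric, swirl-free field $U\in L^2(\mathbb R^3)\cap C^\infty(\mathbb R^3\setminus\{0\})$ that solves (1.1) with $F=0$ in $\mathcal D'(\mathbb R^3)$ and has the following properties.*

*(a) For every $j\ge0$ there are $C_j,K_j$ such that*
$$|\nabla^jU(x)|\le C_j\frac{\log^{K_j}(2/|x|)}{|x|^{1+j}}\quad(|x|\le1),\qquad |\nabla^jU(x)|\le \frac{C_j}{|x|^{2+j}}\quad(|x|\ge1).$$

*(b) $U\in L^q$ for $3/2<q<3$, $\nabla U\in L^q$ for $1<q<3/2$, $U\in H^s$ for $s<1/2$, and $U\in\mathcal{PM}^a$ for $1\le a<2$.*

*(c) The origin is singular: $U\notin L^3(B_1)$ and $\limsup_{x\to0}|x||U(x)|=\infty$.*

The same datum therefore produces both smooth and singular evolutions.

**Corollary 2.** *For every $\tau\in[0,\infty]$, the unforced time-dependent Navier–Stokes equations have a distributional solution in $\bigcap_{s<1/2}C([0,\infty);H^s)$ that equals $U$ for $t\le\tau$ and is smooth for $t>\tau$.*

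Nonuniqueness below $L^3$ is already known, even for Leray–Hopf solutions [9, 8]. Those solutions are smooth for $t>0$. The new point in Corollary 2 is the failure of smoothing. The solutions with $\tau>0$ are not Leray–Hopf solutions.

The conjecture that $|u|\le C/|x|$ implies regularity (see [16, 17]) remains open. Theorem 1 shows that it becomes false if a sufficiently large power of the logarithm is allowed. We do not optimize that power.

**Idea of the proof.** We drive two opposite jets by forces in a thin tube. Their vorticity has one sign in each half-space. We show that whenever the scaled energy $A^2$ of such a flow is large, it concentrates near the axis. The jets then lose only $O(A^{2-c})$ of their momentum per dyadic scale. Seen from the distant scale at which they finally become weak, the forces disappear but the flow survives.

Slow loss of jet momentum was predicted by formal asymptotics by Schneider [15]. Our use of the Bernoulli function is inspired by [1, 7, 11], and our use of signed vorticity by [6].

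## 2. Preliminaries

Constants $C,c>0$, and those implicit in $\lesssim$, are absolute unless stated otherwise. They may change from line to line, also in exponents. We use cylindrical coordinates $(\rho,\varphi,z)$ and write $r=|x|$. Fix a smooth even function $\zeta$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Put
$$E(R)=\frac1R\int_{B_R}|u|^2.$$
The scaling $u\mapsto\lambda u(\lambda x)$ replaces $E(R)$ by $E(\lambda R)$. The weak form of (1.1) is
$$\int u\otimes u:\nabla\Phi+u\cdot\Delta\Phi+p\operatorname{div}\Phi+F\cdot\Phi=0.\tag{2.1}$$

**Lemma 3.** *If $u$ is a smooth unforced solution in $B_2$ and $\|u\|_{L^2(B_2)}\le M$, then $\|u\|_{C^j(B_1)}\le C_jM(1+M)^{C_j}$.*

*Proof.* Let $3/2\le s<t\le7/4$, and let $\gamma$ be a cutoff between $B_s$ and $B_t$. Test with $\gamma^2u-w$, where $w$ is the Bogovskii solution of $\operatorname{div}w=u\cdot\nabla\gamma^2$ in $B_t$. This gives
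$$\int_{B_s}|\nabla u|^2\lesssim (t-s)^{-1}\big(M\|\nabla u\|_{L^2(B_t)}+\|u\|^3_{L^3(B_t)}\big).$$
Since $\|u\|_3^3\lesssim M^{3/2}\|\nabla u\|_2^{3/2}+M^3$ on $B_t$, we get
$$\int_{B_s}|\nabla u|^2\le\tfrac12\int_{B_t}|\nabla u|^2+C(t-s)^{-4}(M^2+M^6).$$
The usual iteration yields $\|\nabla u\|_{L^2(B_{3/2})}\lesssim M+M^3$. Finitely many applications of the interior Stokes estimates [17] finish the proof. ∎

### Symmetric flows

Call a vector field *symmetric* if it is equivariant under all orthogonal maps preserving the $z$-axis. Then $u=u_\rho e_\rho+u_ze_z$, with $u_\rho$ even and $u_z$ odd in $z$. Define
$$\operatorname{curl}u=\omega e_\varphi,\qquad \Omega=\frac\omega\rho,\qquad \psi=\int_0^\rho s\,u_z(s,z)\,ds,\qquad H=p+\tfrac12|u|^2,$$
so that $\omega=\partial_zu_\rho-\partial_\rho u_z$.

Let $\Delta_5=\partial_\rho^2+\frac3\rho\partial_\rho+\partial_z^2$ be the Laplacian on axisymmetric functions in $\mathbb R^5$. For a smooth symmetric solution with $F=F_ze_z$, the functions $\Omega$ and $\psi/\rho^2$ are smooth on $\mathbb R^5$ and odd in $z$. They satisfy
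$$|\nabla\psi|=\rho|u|,\qquad u\cdot\nabla\psi=0,\qquad \operatorname{div}(\rho^{-2}\nabla\psi)=\Delta_5(\psi/\rho^2)=-\Omega,\tag{2.2}$$
$$-\Delta_5\Omega+u\cdot\nabla\Omega=-\rho^{-1}\partial_\rho F_z,\tag{2.3}$$
$$\nabla H=u\times\operatorname{curl}u+\Delta u+F,\qquad |\Delta u|\le\rho|\nabla\Omega|+2|\Omega|.\tag{2.4}$$
For each $z$, each $a>0$ and $0\le\theta\le1$, Hardy's inequality gives
$$\int_0^a\rho^{\theta-4}\psi^2\,\rho\,d\rho\le4\int_0^a\rho^\theta u_z^2\,\rho\,d\rho.\tag{2.5}$$
Let $G$ be an axisymmetric test function supported where $F=0$. Multiplying the vertical component of (1.1) by $G$ and integrating over $z>0$ gives
$$-\int_{z=0}Gp=-\int_{z=0}u_\rho\partial_\rho G+\int_{z>0}\big(u_z\,u\cdot\nabla G+p\,\partial_zG+u_z\Delta G\big).\tag{2.6}$$

Call a smooth symmetric solution on $\mathbb R^3$ *admissible* if $F=F_ze_z$ has compact support, $u$ and $p$ tend to zero at infinity, and
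$$F_z\ge0,\qquad \Omega\ge0\qquad\text{for }z>0.$$
For such a flow, $\Omega=0$ on $z=0$, and (2.4) gives $\partial_\rho H=\rho\,\partial_z\Omega\ge0$ there. Since $H\to0$ at infinity,
$$H\le0,\quad\text{that is,}\quad -p\ge\tfrac12u_\rho^2,\qquad\text{on }z=0.\tag{2.7}$$

The sign of the vorticity also lets the vertical velocity control the horizontal velocity.

**Lemma 4.** *Let $u$ be admissible and let $0\le\chi\in C_c^\infty(\{z>0\})$ be axisymmetric. Then*
$$\|\chi u_\rho\|_2\le\|\chi u_z\|_2+C\Big\|\frac\psi\rho\big(|\nabla\chi|+\rho|\Delta\chi|\big)\Big\|_2.$$

*Proof.* Let $w=\chi\omega e_\varphi$, $\Psi_1=(-\Delta)^{-1}w$ and $v=\operatorname{curl}\Psi_1$. As quadratic forms in $w$, the quantities $\|v\|_2^2$ and $\|v_\rho\|_2^2=\|\partial_z\Psi_1\|_2^2$ have kernels $1/(4\pi r)$ and $(\partial_z^2r)/(8\pi)$. Hence
$$\|v_z\|_2^2-\|v_\rho\|_2^2=\frac1{4\pi}\iint\frac{(z-z')^2}{|x-x'|^3}\,w(x)\cdot w(x')\,dx\,dx'\ge0.$$
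The sign follows from $\chi\omega\ge0$ and from $\int_0^{2\pi}(a-b\cos\varphi)^{-3/2}\cos\varphi\,d\varphi\ge0$ for $a>b\ge0$.

The field $\Psi=(\psi/\rho)e_\varphi$ satisfies $\operatorname{curl}\Psi=u$ and $-\Delta\Psi=\omega e_\varphi$. So $\Psi_2=\chi\Psi-\Psi_1$ solves
$$-\Delta\Psi_2=-2\partial_j(\Psi\,\partial_j\chi)+\Psi\Delta\chi.$$
Since $\Psi_2$ is axisymmetric and azimuthal, $|\Psi_2|/\rho\le|\nabla\Psi_2|$. Testing with $\Psi_2$ therefore gives
$$\|\nabla\Psi_2\|_2\le2\|\Psi\otimes\nabla\chi\|_2+\|\rho\Psi\Delta\chi\|_2.$$
The lemma follows from $\chi u=v+\operatorname{curl}\Psi_2-\nabla\chi\times\Psi$. ∎

## 3. Estimates away from the axis

Call an admissible flow *$A$-controlled* if
$$\operatorname{supp}F\subset\Gamma:=\{\rho\le|z|/A\},\qquad \int_{B_R}|u|^2\le A^2\max(R,R^{1/2})\quad\text{for all }R>0.\tag{3.1}$$
This property is preserved by $u\mapsto\lambda u(\lambda x)$ for $\lambda\ge1$. From here through Proposition 9, $u$ is $A$-controlled and $A$ exceeds a large absolute constant.

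**Lemma 5.** *Let $L\ge1$ and $g\in C_c^\infty(B_{4L}\setminus\Gamma)$, with $|\nabla^jg|\le ML^{-j}$ for $j\le2$. Then $|\int pg|\lesssim MLA^2$.*

*Proof.* The field $\Phi(x)=x\int_0^1g(\tau x)\tau^2\,d\tau$ vanishes on $\Gamma$ and satisfies
$$\operatorname{div}\Phi=g,\qquad |\nabla^j\Phi|\lesssim ML^{1-j}(1+r/L)^{-2-j}\quad(j\le2).$$
It may be used in (2.1) because $u,p\to0$ at infinity. Sum (3.1) over dyadic annuli. ∎

For $0<\delta\le1/4$ put $D_\delta=\{\delta<\rho<1/\delta,\ |z|<1/\delta\}$.

**Lemma 6.** *For $A^{-1/4}\le\delta\le1/4$,*
$$\sup_{D_\delta}(|\Omega|+H_+)\le A^C,\qquad \int_{D_\delta}|\Omega|\le\delta^{-C}A,\qquad \int_{D_\delta}\frac{|\Delta u|^2}{1+|\Omega|}\le\delta^{-C}A^{5/2}.$$

*Proof.* We prove the first two bounds in the larger range $\delta\ge A^{-1/3}$, in which $D_{\delta/4}$ does not meet $\Gamma$.

Lemma 3, on balls of radius $\delta/2$, bounds $u$ and its first two derivatives by $A^C$ in $D_\delta$. The bound for $H_+$ follows by integrating (2.4) from $z=0$ and using (2.7).

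Let $\gamma$ be an axisymmetric cutoff between $D_\delta$ and $D_{\delta/2}$, independent of $z$ near $z=0$, with derivatives up to third order bounded by $\delta^{-C}$. Take $G=\gamma^2$ in (2.6), and apply Lemma 5 to $1_{z>0}\partial_zG$. By (2.7),
$$\tfrac12\int_{z=0}\gamma^2u_\rho^2\le2\int_{z=0}\gamma|\partial_\rho\gamma||u_\rho|+\delta^{-C}A^2.$$
Thus $\int_{z=0}\gamma^2u_\rho^2\le\delta^{-C}A^2$. The second bound now follows from
$$\frac1{2\pi}\int_{z>0}G\Omega\,dx=-\int (Gu_\rho)(\rho,0)\,d\rho-\iint_{z>0}(u_\rho\partial_zG-u_z\partial_\rho G)\,d\rho\,dz.$$

For the third bound, put
$$I(\delta)=\int_{D_\delta}\frac{|\nabla\Omega|^2}{1+|\Omega|},\qquad M(\delta)=\sup_{D_\delta}|\Omega|.$$
For $\delta/2<\sigma<\delta$, regard $D_\sigma$ as a rectangle in the $(\rho,z)$-plane. By the maximum principle for (2.3), $M(\delta)\le\max_{\partial D_\sigma}|\Omega|$. Since $\Omega$ vanishes at a point of $\partial D_\sigma$, this is at most $\int_{\partial D_\sigma}|\nabla\Omega|\,d\ell$. Averaging in $\sigma$ and using the second bound,
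$$M(\delta)\le\delta^{-C}\int_{D_{\delta/2}}|\nabla\Omega|\le\delta^{-C}A^{1/2}I(\delta/2)^{1/2}.$$

Let $N''(s)=1/(1+|s|)$ with $N(0)=N'(0)=0$. Where $F=0$,
$$(\Delta_5-u\cdot\nabla)N(\Omega)=\frac{|\nabla\Omega|^2}{1+|\Omega|}.$$
Multiply by $\gamma$ and integrate by parts. The first bound gives $N(\Omega)\lesssim|\Omega|\log A$, so
$$\begin{aligned}I(\delta)&\le\delta^{-C}\log A\int_{D_{\delta/2}}|\Omega|(1+|u|)\\&\le\delta^{-C}(\log A)\,A\,\big(AM(\delta/2)\big)^{1/2}\le\delta^{-C}(\log A)A^{7/4}I(\delta/4)^{1/4}.\end{aligned}$$
Iterate this a fixed number of times, ending with $I\le A^C$. The map $\alpha\mapsto(7+\alpha)/4$ is a contraction with fixed point $7/3<5/2$. Hence $I(\delta)\le\delta^{-C}A^{5/2}$ for $\delta\ge A^{-1/4}$. Now use (2.4). ∎

## 4. The Bernoulli function is almost nonpositive away from the axis

**Proposition 7.** *For every sufficiently small fixed $c_1>0$, with $\varepsilon=A^{-c_1}$,*
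$$\int_{D_\varepsilon}H_+\le\varepsilon A^2.$$

The proof uses a field $V=\beta(H)u$ that vanishes on $z=0$. Up to viscous errors, $V$ is divergence-free and has nonnegative vorticity in $z>0$. Testing against a harmonic dipole shows that this vorticity is small.

*Proof.* It suffices to find one such $c_1$, since the assertion weakens as $c_1$ decreases. All integrals in this proof are restricted to $z>0$. Set
$$L=A^a,\qquad t=A^2/L,\qquad k=AL^{-m},\qquad\delta=L^{-m-1}.$$
We first choose $m$ large and then $a>0$ small; in particular $\delta\ge A^{-1/4}$. Define
$$\beta(s)=\log(1+s_+/t),\qquad V=\beta(H)u,\qquad\gamma=\zeta(r/L)\big(1-\zeta(\rho/\delta)\big).$$
Below, $\beta$ and $\beta'$ are evaluated at $H$, with $\beta'(0)=0$.

The field $V$ is locally Lipschitz and vanishes on $z=0$ by (2.7). On $\operatorname{supp}\gamma$ we have $F=0$, $0\le\beta'\le1/t$ and, by Lemma 6, $\beta\lesssim\log A$. There (2.4) gives, almost everywhere,
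$$\operatorname{div}V=\beta'\,u\cdot\Delta u,\qquad \operatorname{curl}V=(\beta+\beta'|u|^2)\,\omega e_\varphi+\beta'\,\Delta u\times u.\tag{4.1}$$

**Step 1: testing against a dipole.** Let $d=|x+e_z|$, which is comparable to $1+r$ for $z>0$. Put
$$W=\rho d^{-3}e_\varphi,\qquad \Pi=-(z+1)d^{-3},\qquad \Theta=\min(|\psi|/k,1).$$
Then $\operatorname{curl}W=\nabla\Pi$, $|\Pi|\le d^{-2}$ and $|\nabla\Pi|\lesssim d^{-3}$. Integration by parts gives
$$\int\gamma W\cdot\operatorname{curl}V=\int V\cdot(\nabla\gamma\times W)+\int\gamma(1-\Theta)V\cdot\nabla\Pi+\int\gamma\Theta V\cdot\nabla\Pi.$$
Call the terms on the right $T_1,T_2,T_3$. From (3.1) and Cauchy–Schwarz,
$$\int|u|^2d^{-2}\lesssim A^2,\qquad\int_{r>L}|u|d^{-3}\lesssim A/L,\qquad\int_{\rho<\sigma}|u|d^{-3}\lesssim\sigma A.\tag{4.2}$$
In particular $|T_1|\lesssim(A/L)\log A$.

The part of $T_2$ outside $D_{1/L}$ obeys the same bound. For the remaining part, test $\operatorname{div}(\rho^{-2}\nabla\psi)=-\Omega$ with $\max(-k,\min(\psi,k))$ times a cutoff between $D_{1/L}$ and $D_{1/(2L)}$. Lemma 6 gives
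$$\int_{D_{1/L}\cap\{|\psi|<k\}}|u|^2\le L^CkA.$$
So that part is at most $L^{C-m/2}A\log A$, with $C$ independent of $m$. Fix $m=2C+2$. Then $|T_2|\lesssim(A/L)\log A$.

Since $u\cdot\nabla\Theta=0$,
$$T_3=-\int\Pi\,\Theta\,V\cdot\nabla\gamma-\int\Pi\,\gamma\Theta\,\beta'\,u\cdot\Delta u.$$
In the first integral, the region $r>L$ is handled by (4.2). On each horizontal disc $\{\rho<2\delta\}$, both $\sup|\psi|$ and $\int|u|$ are at most $C\delta$ times the $L^2$ norm of $u$ on that disc. Hence the region $\rho<2\delta$ contributes at most
$$\frac{C\log A}{k\delta}\int_{\rho<2\delta}|\psi||u|d^{-2}\lesssim\frac{\delta A^2}{k}\log A=\frac AL\log A.$$

Together with (4.1), these estimates give
$$J:=\int\gamma\frac{\rho^2}{d^3}\,\Omega\,(\beta+\beta'|u|^2)\lesssim\frac AL\log A+\int\gamma\beta'|u||\Delta u|.$$
By Lemma 6, the last integral is at most
$$\Big(\int\gamma\beta'(1+\Omega)|u|^2\Big)^{1/2}\Big(\frac1t\int_{D_\delta}\frac{|\Delta u|^2}{1+\Omega}\Big)^{1/2}\le\delta^{-C}(J+1)^{1/2}A^{1/4}.$$
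For small $a$ we conclude that
$$J\lesssim\frac AL\log A+\delta^{-C}A^{1/2}\lesssim\frac AL\log A.\tag{4.3}$$

**Step 2: recovering $H_+$.** Let $g=(\sqrt{H_+}-\sqrt t)_+$. On $\{H>t\}$ we have $\beta\ge\log2$ and $\beta'\ge1/(2H)$. Thus (2.4) gives, where $F=0$,
$$|\nabla g|\lesssim\rho\,\Omega\,(\beta+\beta'|u|^2)+t^{-1/2}|\Delta u|.$$
Let $2/L\le\varepsilon\le1/4$, so that $\gamma=1$ on $D_\varepsilon$. Lemma 6 and Cauchy–Schwarz give $\int_{D_\varepsilon}|\Delta u|\le\varepsilon^{-C}A^{7/4}$. Taking $a\le1/6$ and using (4.3),
$$\int_{D_\varepsilon}|\nabla g|\le\varepsilon^{-C}\frac AL\log A.$$
Since $g=0$ on $z=0$, the two-dimensional Sobolev–Poincaré inequality in $(\rho,z)$ gives a bound of the same form for $\|g\|_{L^2(D_\varepsilon)}$. As $H_+\le2t+2g^2$,
$$\int_{D_\varepsilon}H_+\le\varepsilon^{-C}A^2/L.$$
By symmetry this also holds over both halves of $D_\varepsilon$. Choose $\varepsilon=L^{-1/(C+1)}$. ∎

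## 5. The energy concentrates near the axis

**Proposition 8.** *There is an absolute $c_2\in(0,1)$ such that*
$$\int_{B_R}\rho|u|^2\lesssim A^{2-c_2}R^2\qquad\text{for all }R\ge1.$$

*Proof.* By scaling, we may take $R=1$. Let $\varepsilon=A^{-c_1}$ be as in Proposition 7. Let $\theta\in(0,1/4]$ be an absolute constant, chosen at the end. Until then, constants do not depend on $\theta$. Put $s=\varepsilon^{\theta/3}$, $L=1/s$ and
$$w(\rho)=\begin{cases}s^{-2\theta}\rho^\theta,&\rho\le s,\\ \rho^{-\theta},&s\le\rho\le1,\\ \rho^{-3/2},&\rho\ge1.\end{cases}$$
On these three intervals, $n:=2+\rho w'/w$ equals $2+\theta$, $2-\theta$ and $1/2$, respectively. Note that $w\le s^{-\theta}$. Let
$$\kappa(\rho)=\big(1-\zeta(\rho/\varepsilon)\big)\zeta(\rho/L),\qquad h(z)=\zeta(z/L).$$
Write $\rho\kappa'=\kappa_1+\kappa_2$, where $\kappa_1\ge0$ is supported in $[\varepsilon,2\varepsilon]$ and $\kappa_2$ in $[L,2L]$. Both are bounded.

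**Step 1: horizontal momentum.** Test (1.1) with the Lipschitz field $\Phi=\rho w\kappa h^2e_\rho$. It satisfies
$$\operatorname{div}\Phi=h^2w(n\kappa+\kappa_1+\kappa_2),$$
$$u\otimes u:\nabla\Phi=h^2w\big((n-1)\kappa+\kappa_1+\kappa_2\big)u_\rho^2+2\rho w\kappa hh'u_\rho u_z.$$
Substituting $p=H-|u|^2/2$, except in the term containing $\kappa_2$, gives
$$\begin{aligned}\int h^2w\kappa\Big[\frac n2u_z^2+\Big(1-\frac n2\Big)u_\rho^2\Big]={}&\int Hh^2w(n\kappa+\kappa_1)+\frac12\int h^2w\kappa_1(u_\rho^2-u_z^2)\\&+\int h^2w\kappa_2(p+u_\rho^2)+2\int\rho w\kappa hh'u_\rho u_z-\int\omega\,\partial_z\Phi_\rho.\end{aligned}$$
Set
$$Z=\int h^2w\kappa u_z^2,\qquad Q_-=\int_{\rho<s}h^2w\kappa u_\rho^2,\qquad Q_+=\int_{\rho>s}h^2w\kappa u_\rho^2.$$
The five terms on the right have the following upper bounds.

1. $Cs^{-\theta}\varepsilon A^2$, by Proposition 7.
2. $Cs^{-2\theta}\varepsilon^\theta LA^2\lesssim sA^2$, by (3.1).
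3. $CL^{-1/2}A^2$, by Lemma 5 and (3.1).
4. $\frac18Z+8\int\rho^2w\kappa h'^2u_\rho^2\le\frac18Z+CL^{-1/2}A^2$.
5. $\varepsilon^{-C}A\le\varepsilon A^2$, by Lemma 6, if $c_1$ is small.

Consequently
$$\frac18Z+\frac\theta2Q_+\le\frac\theta2Q_-+Cs^{1/2}A^2.\tag{5.1}$$

**Step 2: absorbing $Q_-$.** Apply Lemma 4 with
$$\chi=s^{-\theta}\rho^{\theta/2}\kappa(\rho)\,\zeta(\rho/s)\big(1-\zeta(z/s)\big)h(z)\,1_{z>0}.$$
By symmetry and (3.1),
$$Q_-\le2\|\chi u_\rho\|_2^2+s^{-\theta}\int_{B_{3s}}|u|^2\le2\|\chi u_\rho\|_2^2+Cs^{1/4}A^2.$$
Also $\|\chi u_z\|_2^2\lesssim Z$. The function $\chi$ is supported in $\Sigma=\{\rho\le2s,\ |z|\le2L\}$, where
$$|\nabla\chi|+\rho|\Delta\chi|\lesssim s^{-\theta}\rho^{\theta/2-1}(h+s^2).$$
By (2.5), the square of the error term in Lemma 4 is at most
$$Cs^{-2\theta}\int_\Sigma\rho^\theta u_z^2(h^2+s^4)\lesssim Z+s^{-2\theta}\varepsilon^\theta LA^2+s^{4-\theta}LA^2\lesssim Z+sA^2.$$
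Therefore $Q_-\le C_0Z+Cs^{1/4}A^2$, with $C_0$ independent of $\theta$.

Fix $\theta=\min(1/4,1/(8C_0))$. Then (5.1) gives $Z+Q_+\lesssim s^{1/4}A^2$. On $B_1\cap\{\rho>s\}$ we have $h^2w\kappa\ge1$. Hence
$$\int_{B_1}\rho|u|^2\le sA^2+Z+Q_+\lesssim s^{1/4}A^2.$$
This is the claim, with $c_2=c_1\theta/12$. ∎

## 6. The logarithmic bound

**Proposition 9.** *If in addition $E(1)=A^2$, then $E(R)\ge cA^2$ for $20\le R\le\exp(A^{c_2/2})$.*

*Proof.* Fix a smooth function $y(z)\ge0$, supported in $[1/16,2]$ and positive on $[1/8,1]$, with $\int y^2=1$. For $z>0$ put
$$Y(z)=\zeta(5z/R)\int_0^zy^2,\qquad\Phi=\operatorname{curl}\big(\tfrac12\rho\,Y(z)\zeta(\rho/z)e_\varphi\big),$$
and extend $\Phi$ by zero. It is smooth, divergence-free and supported in $B_R\setminus B_{1/16}$. Moreover $|\nabla^j\Phi|\lesssim r^{-j}$ for $j\le2$.

In $\{\rho<z\}$ we have $\Phi=Ye_z-\frac12\rho Y'e_\rho$. Hence $F\cdot\Phi\ge0$, and on the support of $\Phi$,
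$$u\otimes u:\nabla\Phi=1_{\rho<z}\,Y'\big(u_z^2-\tfrac12u_\rho^2\big)+O(\rho|u|^2/r^2).$$
On each dyadic annulus the error integrates to $O(A^{2-c_2})$, by Proposition 8. The viscous term $u\cdot\Delta\Phi$ integrates to $O(A)$ there. Also $|Y'-y^2|\lesssim1/R$. Thus (2.1) gives
$$\int_{\rho<z}y^2\big(u_z^2-\tfrac12u_\rho^2\big)\le CE(R)+CA^{2-c_2}\log R.\tag{6.1}$$

Let $\chi=y(z)\zeta(\rho)$. Replacing $y^21_{\rho<z}$ by $\chi^2$ changes the left side by $O(A^{2-c_2})$. Lemma 4, inequality (2.5) with $\theta=1$, and Proposition 8 give
$$\|\chi u_\rho\|_2^2\le\|\chi u_z\|_2^2+CA^{2-c_2/2}.$$
Since $u_z^2-\frac12u_\rho^2=\frac14|u|^2+\frac34(u_z^2-u_\rho^2)$, the left side of (6.1) is at least $\frac14\|\chi u\|_2^2-CA^{2-c_2/2}$.

Finally, (3.1) and $E(1)=A^2$ give $\int_{B_1\setminus B_{1/4}}|u|^2\ge A^2/2$. The part of this annulus with $|z|<1/8$ has $\rho>1/8$, so it contributes $O(A^{2-c_2})$. Therefore $\|\chi u\|_2^2\ge cA^2$, and (6.1) proves the claim. ∎

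**Proposition 10.** *Let $u\in L^2$ be admissible. Suppose that, for some $\eta,R_*>0$,*
$$\operatorname{supp}F\subset\{\rho\le\eta|z|\},\qquad\sup_RE(R)\le\eta^{-2},\qquad E(R)\le1\ \text{ for }R\ge R_*.$$
*Then, with absolute constants $C$ and $K$,*
$$E(R)\le C\big(1+\log_+(R_*/R)\big)^K\qquad\text{for all }R>0.$$

*Proof.* Let $K=4/c_2$ and $\ell(R)=(2K+\log_+(R_*/R))^K$. Then $\ell$ is nonincreasing and $R^{1/2}\ell(R)$ is nondecreasing.

Since $E$ tends to zero at $0$ and at $\infty$, the ratio $E/\ell$ attains its maximum at some $R_0$. Put $A^2=E(R_0)$. It suffices to show $A^2\lesssim\ell(R_0)$, so we may assume that $A$ is large.

By maximality, $E(RR_0)\le A^2\max(1,R^{-1/2})$ for all $R$. Also $A\le1/\eta$. Hence $R_0u(R_0x)$ is $A$-controlled, and Proposition 9 gives
$$E\big(R_0\exp(A^{c_2/2})\big)\ge cA^2>1.$$
So $A^{c_2/2}\le\log(R_*/R_0)$, which gives $A^2\le\ell(R_0)$. ∎

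## 7. Construction of the solution

### Approximate problems

For $0<\eta<1$ let
$$f_\eta=\eta^{-2}\zeta(2\rho/\eta)\,q(z)\,e_z.$$
Here $q$ is a fixed smooth odd function, nonnegative for $z>0$ and supported in $1\le|z|\le2$. We normalize it so that $\int z\,f_\eta\cdot e_z=1$. Then $\int f_\eta=0$ and $\|f_\eta\|_1\le1$. The support of $f_\eta$ lies in $(B_3\setminus B_1)\cap\{\rho\le\eta|z|\}$.

Let $X$ be the Banach space of continuous symmetric fields with finite norm $\|u\|_X=\sup(1+r)^{7/4}|u|$. Let $S$ be the Stokes fundamental tensor, for which $|\nabla^jS|\le C_jr^{-1-j}$. For $b\ge0$ define
$$T(b,u)=b\,S*f_\eta-S*\operatorname{div}(u\otimes u).$$
This map is continuous. It sends bounded sets to equicontinuous families that are uniformly $O((1+r)^{-2})$, so it is compact.

A fixed point is a smooth solution of (1.1) with $F=bf_\eta$. By Lemma 3 and scaling, $\nabla^ju=O(r^{-7/4-j})$ at infinity. We may therefore normalize $p\to0$, and the energy identity $\int|\nabla u|^2=\int F\cdot u$ holds.

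The right side of (2.3) is nonnegative for $z>0$. Moreover $\Omega=0$ on $z=0$, and $|\Omega|\le|\nabla\operatorname{curl}u|\to0$ at infinity. The maximum principle in the upper half of $\mathbb R^5$ gives $\Omega\ge0$ there. Thus **every fixed point is admissible**. The same principle applied to (2.2) gives $\psi\ge0$ for $z>0$.

Test (2.1) with a fixed divergence-free field in $C_c^\infty(B_4)$ that equals $(-x_1/2,-x_2/2,z)$ on $B_3$. This gives
$$b\lesssim1+E(4).\tag{7.1}$$

For a small absolute constant $e_0\in(0,1)$, define
$$R_*=\inf\{R\ge4:\ E(R')\le e_0\text{ for all }R'\ge R\}.$$
This is finite because $X\subset L^2$.

**Lemma 11.** *Every fixed point satisfies $\sup_RE(R)\le R_*^C$, and $|u(x)|\lesssim R_*/r^2$ for $r\ge R_*$.*

*Proof.* For $R\ge1/2$ we have $E(R)\le2R_*$. For $R<1/2$, apply Lemma 3 in the force-free ball $B_1$. This proves the first claim.

For $r\ge R_*$, Lemma 3 on $B(x,r/2)$ gives $|u(x)|\lesssim\sqrt{e_0}/r$. We also have $b\lesssim R_*$ and $\int_{B_{R_*}}|u|^2\le R_*$. For $r\geq 2R_*$, the fixed point equation therefore gives
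$$|u(x)|\lesssim\frac{R_*}{r^2}+\int_{|x'|>R_*}\frac{|u(x')|^2}{|x-x'|^2}\,dx'.\tag{7.2}$$
For $R_*\le r\le2R_*$, inequality (7.2) follows from the preceding pointwise bound.

The number $M=\sup_{r\ge R_*}r^{7/4}|u|$ is finite. Since $r^{-2}*r^{-11/4}=Cr^{-7/4}$, we get $M\lesssim R_*^{3/4}+\sqrt{e_0}\,M$. For small $e_0$ this gives $M\lesssim R_*^{3/4}$. Inserting this into (7.2) proves the second claim. ∎

**Lemma 12.** *For each $\eta$ there are $b>0$ and a fixed point $u_\eta$ with $\sup_RE(R)\le\eta^{-2}$, such that $R_*(u_\eta)\to\infty$ as $\eta\to0$.*

*Proof.* Consider fixed points with $\sup E\le\eta^{-2}$. By (7.1), $b\lesssim\eta^{-2}$. The energy identity and Stokes regularity then bound $\|u\|_\infty$ in terms of $\eta$ alone. With Lemma 11 this gives $\|u\|_X\le C_\eta R_*^{7/4}$.

The set
$$\mathcal O=\{u\in X:\ \sup_RE(R)<\eta^{-2},\ \|u\|_X<C_\eta\eta^{-7/4}\}$$
is a bounded open neighbourhood of $0$.

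If $u=\sigma T(0,u)$ with $0\le\sigma\le1$, the energy identity forces $u=0$. So the Leray–Schauder degree of $I-T(0,\cdot)$ on $\mathcal O$ is $1$. For large $b$, there is no fixed point in $\overline{\mathcal O}$, by (7.1). By homotopy invariance, some $b>0$ has a fixed point on $\partial\mathcal O$.

For this fixed point, either $\eta^{-2}=\sup E\le R_*^C$, or $C_\eta\eta^{-7/4}=\|u\|_X\le C_\eta R_*^{7/4}$. In both cases $R_*\ge\eta^{-c}$. ∎

### Passage to the limit

Put $U_\eta(x)=R_*u_\eta(R_*x)$. For small $\eta$ we have $R_*>4$, so $E(R_*)=e_0$ by continuity. Proposition 10 and Lemma 11 give, uniformly in $\eta$,
$$\int_{B_1}|U_\eta|^2=e_0,\qquad\int_{B_R}|U_\eta|^2\lesssim R\log^K(2/R)\ \ (R\le1),\qquad|U_\eta|\lesssim r^{-2}\ \ (r\ge1).\tag{7.3}$$

The rescaled force $F_\eta=bR_*^3f_\eta(R_*x)$ is supported in $B_{3/R_*}$ and has mean zero. By (7.1) and Proposition 10, $b\lesssim\log^KR_*$. Hence, for every test field $\Phi$,
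$$\Big|\int F_\eta\cdot\Phi\Big|\le\frac{3b}{R_*}\|\nabla\Phi\|_\infty\longrightarrow0.$$

By Lemma 3, a subsequence of $U_\eta$ converges in $C^\infty_{\rm loc}(\mathbb R^3\setminus\{0\})$ to a symmetric field $U$. By (7.3), it also converges strongly in $L^2(\mathbb R^3)$. Thus $U$ is divergence-free, $\int_{B_1}|U|^2=e_0>0$, and
$$\int U\otimes U:\nabla\Phi+U\cdot\Delta\Phi=0$$
for every divergence-free $\Phi\in C_c^\infty(\mathbb R^3)$, including those supported across the origin. By de Rham's theorem, $U$ solves (1.1) with $F=0$.

## 8. Proofs of the main statements

In this section constants may depend on $U$ and on the exponents.

**Proof of Theorem 1.** Part (a) follows from (7.3) and Lemma 3, rescaled to $B(x,r/2)$.

*Part (b).* The Lebesgue bounds follow from (a). They allow us to take the pressure $P=\mathcal R_i\mathcal R_j(U_iU_j)$, where the $\mathcal R_i$ are the Riesz transforms. It lies in $L^q$ for $1<q<3/2$, is smooth away from $0$, and is $O(r^{-3})$ at infinity.

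Decompose $U$ smoothly into pieces $U^\lambda$ supported where $r\sim\lambda\in2^{\mathbb Z}$. By (a) with $j\le3$,
$$|\widehat{U^\lambda}(\xi)|\lesssim(1+\lambda|\xi|)^{-3}\begin{cases}\lambda^2\log^C(2/\lambda),&\lambda\le1,\\ \lambda,&\lambda>1.\end{cases}$$
Summing over $\lambda$,
$$|\hat U(\xi)|\lesssim\frac{\log^C(2+|\xi|)}{|\xi|(1+|\xi|)}.$$
This gives the assertions about $H^s$ and $\mathcal{PM}^a$.

*Part (c).* If $U\in L^3(B_1)$, or if $U=o(1/r)$ at the origin, then $U$ is smooth by [10]. The energy identity then gives $U=0$, a contradiction. It remains to show that $|U|\le C/r$ would imply $U=o(1/r)$.

Assume $|U|\le C/r$. Lemma 3 and the equation give $|\nabla^jU|\le C_jr^{-1-j}$ and $|P|\lesssim r^{-2}$. The signs of $\Omega$ and $\psi$ pass to the limit, so (2.7) holds for $U$ away from $0$.

Use (2.6) with $G=\zeta(r)(1-\zeta(r/\lambda))$. Its right side stays bounded as $\lambda\to0$. Therefore $\int_{z=0}U_\rho^2<\infty$.

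This integral is scale invariant. So any $C^\infty_{\rm loc}(\mathbb R^3\setminus\{0\})$ limit of $\lambda U(\lambda x)$, as $\lambda\to0$, has zero horizontal velocity on $z=0$. For such a limit, $\psi/\rho^2$ is nonnegative and superharmonic in the upper half of $\mathbb R^5$. It vanishes together with its normal derivative on the boundary, away from the origin. Hopf's lemma shows that it vanishes identically. Every such limit is therefore zero, which means $U=o(1/r)$. ∎

**Proof of Corollary 2.** It suffices to find a solution $v$ with $v(0)=U$ that is smooth for $t>0$ and continuous in every $H^s$, $0\le s<1/2$. The required solutions are then $U$ for $t\le\tau$ and $v(t-\tau)$ for $t>\tau$.

Let $U^{\le N}$ be the Fourier truncation of $U$ to $|\xi|\le N$. Axisymmetric swirl-free $H^2$ data generate global strong solutions, along which $\|\Omega(t)\|_2$ is nonincreasing. This is the theorem of Ladyzhenskaya and Ukhovskii–Yudovich; see [12]. Let $v_n$ be the solution with datum $U^{\le n}$. Its vorticity satisfies
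$$\frac12\frac d{dt}\|\omega\|_2^2+\|\nabla^2v_n\|_2^2=\int(v_n)_\rho\,\Omega\,\omega\lesssim\|\Omega\|_2\|\omega\|_2^{3/2}\|\nabla^2v_n\|_2^{1/2}.$$
Hence
$$\frac d{dt}\|\nabla v_n\|_2^2\lesssim\|\Omega\|_2^{4/3}\|\nabla v_n\|_2^2.\tag{8.1}$$

Fix a small $a>0$ and let $1\le N\le n$. By Theorem 1(b),
$$\|\nabla U^{\le N}\|_2^2\le M:=CN^{1+a},\qquad\|U^{\le n}-U^{\le N}\|_2^2\lesssim N^{-1+a}.$$
The energy estimate for $w=v_n-U^{\le N}$, with the Sobolev and Young inequalities, gives
$$\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\lesssim M+M^2\|w\|_2^2.$$
With $T=M^{-2}$ it follows that
$$\sup_{t\le T}\|w\|_2^2+\int_0^T\|\nabla v_n\|_2^2\,dt\lesssim N^{-1+a}.\tag{8.2}$$

So at some time $t_0\le T/2$ we have $\|\nabla v_n\|_2^2\le M_1:=CN^{1+3a}$, and we may take $M_1\ge M$. The local $H^1$ theory on $[t_0,t_0+cM_1^{-2}]$ provides $t_1\le T$ with
$$\|\nabla v_n(t_1)\|_2^2\lesssim M_1,\qquad\|\Omega(t_1)\|_2^2\le\|\nabla^2v_n(t_1)\|_2^2\lesssim M_1^3.$$
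By (8.1), (8.2) and the monotonicity of $\|\Omega\|_2$,
$$\|\nabla v_n(T)\|_2^2\lesssim M_1+M_1^2N^{-1+a}\lesssim N^{1+7a}.$$
Interpolating with (8.2), we obtain, uniformly in $n$,
$$\|v_n(T)-U^{\le N}\|_{H^s}^2\lesssim N^{2s-1+7a}.\tag{8.3}$$

Inequality (8.1) and the energy identity also bound $v_n$ in $L^\infty(T,\infty;H^1)$, uniformly in $n$. A subsequence therefore converges to a Leray–Hopf solution $v$ with datum $U$ that is strong, hence smooth, for $t>0$.

Given $s<1/2$, choose $7a<1-2s$. Every small $T$ corresponds to a real $N$, with $N\to\infty$ as $T\to0$. So (8.3) shows that $v(T)\to U$ in $H^s$. ∎

## References

1. C. J. Amick, *On Leray's problem of steady Navier–Stokes flow past a body in the plane*, Acta Math. 161 (1988).
2. J. Bang, C. Gui, H. Liu, Y. Wang, C. Xie, *Rigidity of steady solutions to the Navier–Stokes equations in high dimensions and its applications*, arXiv:2306.05184.
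3. M. Cannone, G. Karch, *Smooth or singular solutions to the Navier–Stokes system?*, J. Differential Equations 197 (2004).
4. A. Cheskidov, H. Hou, *On non-uniqueness of mild solutions and stationary singular solutions to the Navier–Stokes equations*, arXiv:2603.03666.
5. H. J. Choe, H. Kim, *Isolated singularity for the stationary Navier–Stokes system*, J. Math. Fluid Mech. 2 (2000).
6. J.-M. Delort, *Existence de nappes de tourbillon en dimension deux*, J. Amer. Math. Soc. 4 (1991).
7. J. Frehse, M. Růžička, *On the regularity of the stationary Navier–Stokes equations*, Ann. Scuola Norm. Sup. Pisa 21 (1994).
8. T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.
9. T. Y. Hou, Y. Wang, C. Yang, *Nonuniqueness of Leray–Hopf solutions to the unforced incompressible 3D Navier–Stokes equation*, arXiv:2509.25116.
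10. H. Kim, H. Kozono, *A removable isolated singularity theorem for the stationary Navier–Stokes equations*, J. Differential Equations 220 (2006), 68–84.
11. M. Korobkov, K. Pileckas, R. Russo, *Solution of Leray's problem for stationary Navier–Stokes equations in plane and axially symmetric spatial domains*, Ann. of Math. 181 (2015).
12. S. Leonardi, J. Málek, J. Nečas, M. Pokorný, *On axially symmetric flows in $\mathbb R^3$*, Z. Anal. Anwendungen 18 (1999).
13. X. Luo, *Stationary solutions and nonuniqueness of weak solutions for the Navier–Stokes equations in high dimensions*, Arch. Ration. Mech. Anal. 233 (2019).
14. H. Miura, T.-P. Tsai, *Point singularities of 3D stationary Navier–Stokes flows*, J. Math. Fluid Mech. 14 (2012).
15. W. Schneider, *Decay of momentum flux in submerged jets*, J. Fluid Mech. 154 (1985).
16. V. Šverák, *On Landau's solutions of the Navier–Stokes equations*, J. Math. Sci. 179 (2011); arXiv:math/0604550.
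17. T.-P. Tsai, *Lectures on Navier–Stokes Equations*, Graduate Studies in Mathematics 192, AMS, 2018.
18. X. Zhao, *Compactly supported finite-energy stationary solutions of the three-dimensional Navier–Stokes equations*, arXiv:2608.17383.
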